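\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[round,comma]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\WEq}{\operatorname{\mathsf{WEq}}}
\newcommand{\bdelta}{\boldsymbol{\delta}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Dynamic Congestion Games with Arbitrary Inflows:\\
All Equilibria up to an Additive Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study dynamic congestion games in which players travel from a common source to a common destination along edges with transit times and first-in-first-out queues. We solve these games up to an additive constant, for every network and every inflow. In every Nash equilibrium, each player arrives within a constant of the time at which she would leave a single queue whose capacity is that of a minimum cut. The constant does not depend on the inflow, which may exceed capacity by any amount and for any length of time. For uniformly fastest route equilibria, and for Nash flows over time, a formula of the same kind holds at every vertex, with rates computed from the capacities alone. It determines the delay in every queue.

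There are three main consequences.

First, selfish routing is optimal up to a constant delay per player, even against a planner who knows all future demand.

Second, under random inflows the price of anarchy of every network tends to one in heavy traffic.

Third, we settle the conjecture of Scarsini, Schr\"oder, and Tomala on the cost of seasonality. Their formula for parallel networks is valid in all networks up to a bounded error per player. Without the error term the conjecture is false, already on four vertices.

\bigskip
\noindent\textbf{Keywords}: network games, flows over time, selfish routing, price of anarchy, heavy traffic, seasonality.
\end{abstract}

\section{Introduction}\label{se:intro}

The demand for a road or a communication link varies over time. It has rush hours, seasons, and random bursts, and often exceeds capacity for long periods. Dynamic congestion games are meant to describe what selfish users do in these circumstances. Yet their long-run behavior is understood mainly when the inflow is constant or the network has a special topology.

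The difficulty is that selfish choices leave traces. A player who takes her fastest route may block two others, or cause a bottleneck to stand idle while traffic waits elsewhere. \citet{SST} showed that such losses can persist forever, even when the inflow is constant. When the inflow varies, every new burst starts a new transient in a network that still carries the queues of the earlier ones. One might expect the losses to accumulate, or at least to grow with the size of the bursts.

We prove that they do neither. Whatever the inflow, the whole network behaves in equilibrium like its minimum cut, up to a delay that depends only on the network. The same analysis locates all the long queues inside the network and gives their delays.

\subsection{Model}

We use the atomic model of \citet{SST}. At each stage finitely many players leave the source, and each chooses a route to the destination. An edge has a transit time and a capacity. Players who cannot leave an edge wait in a first-in-first-out queue, with ties broken by a global priority. The graph may have cycles, and the inflow is an arbitrary sequence. We consider all pure Nash equilibria, exact or approximate. Special attention goes to uniformly fastest route (UFR) equilibria, in which players also reach intermediate vertices as early as they can. We also treat the nonatomic model of \citet{KS}.

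\subsection{Results}

Let $a_1\le a_2\le\cdots$ be the departure times of the players, and put
\begin{equation}\label{eq:A}
A_i(\rho)=\max_{j\le i}\,\{a_j+\rho\,(i-j)\}.
\end{equation}
This is the time at which player $i$ would start service at a single server that spends $\rho$ time units on each player. To each vertex $v$ we attach a number $\rho_v$, obtained from the capacities by a sequence of cut computations. At the destination it is $1/\gamma$, where $\gamma$ is the capacity of a minimum cut.

Our main result, Theorem~\ref{th:main}, says that in every Nash equilibrium player $i$ arrives at time $A_i(1/\gamma)+O(1)$. In a UFR equilibrium she passes each vertex $v$ of her route at time
\[
A_i(\rho_v)+O(1).
\]
The error is uniform over players, inflows, and equilibria. Theorem~\ref{th:fluid} is the nonatomic version.

No planner can beat the minimum cut, so every equilibrium is optimal up to a constant delay per player (Theorem~\ref{th:optimal}). For independent random inflows with mean $\mu<\gamma$ and variance $\varsigma^2$, the total latency per stage is $\varsigma^2/(2(\gamma-\mu))+O(1)$, both in equilibrium and at the optimum (Corollary~\ref{co:random}).

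For periodic inflows, \citet{SST} introduced a distance $D$ from the uniform inflow. They proved that it equals the extra equilibrium cost of seasonality in parallel networks, and conjectured that it bounds this cost in all networks. We show that the extra cost is always $D$ up to a bounded error per player (Corollary~\ref{co:season}), and that the exact conjecture is false (Proposition~\ref{pr:counter}).

\subsection{Related literature}

The deterministic queueing model is due to \citet{Vic}. \citet{KS} described its nonatomic equilibria by earliest-arrival labels and thin flows. They computed thin flows without resetting by successive sparsest cuts, and proved that equilibria are optimal when the inflow is constant and transit times vanish. Our rates $\rho_v$ come from the same decomposition. \citet{CCL} proved existence for time-varying inflows. \citet{CCO} proved that a constant inflow not exceeding capacity leads to a steady state. They conjectured that queues stay bounded under any inflow that never exceeds capacity. \citet{OSV21} showed that under a larger constant inflow the queues eventually grow linearly. We obtain a description for all inflows, of which boundedness is a special case.

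In the atomic model, introduced in similar forms by \citet{WHK} and \citet{SST}, the latter authors computed equilibrium costs for parallel and chain-of-parallel networks. They asked whether queues are bounded in general and how far equilibria can be from optimal. \citet{CCCW} proved boundedness in series-parallel networks when the inflow never exceeds capacity. For constant inflow, \citet{OSV23} proved that packet and approximate equilibria converge to the nonatomic equilibrium, which gives boundedness when packets are sufficiently small. We need no restriction on topology, inflow, or packet size.

Multiplicative bounds on the makespan are studied by \citet{CCOo} and \citet{SSS}, and \citet{CDW} prove for a class of series-parallel networks that a faster inflow cannot increase the makespan. Our bounds are additive. They are informative when demand is large for the given network, and do not control the worst ratio over all networks. In that regime they are a dynamic counterpart of the static heavy-traffic results of \citet{CCMS}. They also establish, for selfish routing with deterministic service, the resource pooling that \citet{Laws} and \citet{KL} derived for controlled networks from Brownian models.

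Our proofs borrow several ideas. The potential function in the Appendix is a variant of that of \citet{CCO}, and Lemma~\ref{le:drift} is a form of their monotonicity inequality. The induction in Lemma~\ref{le:induction} is in the spirit of the induction over hyperplanes of \citet{OSV23} and of the oscillation inequality of \citet{Wil}. The step from optimality at the destination to near-optimality at all vertices has a nonatomic precedent in \citet{OSV23}. The main new step is to apply the potential to the labels truncated from below at the single-server benchmark. The resulting estimate holds for every inflow, and it can be reapplied upstream of each bottleneck.

\subsection{Organization of the paper}

Section~\ref{se:model} defines the game. Section~\ref{se:equilibria} describes its equilibria, Section~\ref{se:efficiency} deals with efficiency, and Section~\ref{se:seasonal} with seasonal inflows. Section~\ref{se:conclusion} lists open problems. The proofs are in the Appendix.

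\section{The model}\label{se:model}

A \emph{network} $\mathcal N$ is a finite directed multigraph $(V,E)$ with a source $s$, which has no incoming edge, and a destination $d$, which has no outgoing edge. Every vertex can be reached from $s$ and can reach $d$. Edge $e$ has an integer transit time $\tau_e\ge0$ and an integer capacity $\gamma_e\ge1$. A \emph{route} is a path from $s$ to $d$ that repeats no vertex. We write $\gamma$ for the capacity of a minimum $s$--$d$ cut, and
\[
N=|V|,\qquad \bar\tau=\max_e\tau_e,\qquad \bar\gamma=\sum_e\gamma_e .
\]

An \emph{inflow} is a sequence $(\delta_t)_{t\ge1}$ of nonnegative integers: $\delta_t$ players depart from $s$ at stage $t$. Players are numbered $1,2,\dots$ in order of priority, and their departure stages satisfy $a_1\le a_2\le\cdots$. A strategy profile gives each player a route. Traffic moves as follows.
\begin{itemize}
\item The users of an edge form a \emph{line}, ordered by stage of entry and then by number.
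\item A player who enters $e$ at stage $z$ leaves it at the first stage $\theta\ge z+\tau_e$ such that everybody ahead of her leaves by stage $\theta$, and fewer than $\gamma_e$ of them leave at $\theta$.
\item She enters the next edge of her route at the same stage $\theta$.
\end{itemize}
The dynamics is well defined even with zero transit times, since each stage can be resolved in order of priority.

Let $t_v(i)$ be the stage at which player $i$ passes a vertex $v$ of her route. Her \emph{latency} is $t_d(i)-a_i$. The \emph{average total latency} $\bar L_T$ is the sum of the latencies of the players who depart by stage $T$, divided by $T$.

\begin{definition}
A profile is an \emph{$\varepsilon$-Nash equilibrium} if no player can reduce her latency by more than $\varepsilon$ by changing her route. It is a \emph{Nash equilibrium} if this holds with $\varepsilon=0$. It is a \emph{UFR equilibrium} if no player can pass any vertex of her route earlier by changing her route.
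\end{definition}

UFR equilibria always exist. They are in general not unique, and other Nash equilibria can be more costly \citep{SST}.

We abbreviate $A_i=A_i(1/\gamma)$. In the network made of one edge with capacity $\gamma$ and transit time zero, player $i$ arrives at stage $\lfloor A_i\rfloor$. We call this network the \emph{single bottleneck}.

\section{Equilibria for arbitrary networks and inflows}\label{se:equilibria}

\subsection{Bottleneck rates}

The rates are found by removing the tightest bottleneck and treating the traffic that crosses it as a demand on the rest of the network.

A \emph{system} $(U,b)$ consists of a set $U\subseteq V$ containing $s$ and of demands $b_v\ge0$ for $v\in U\setminus\{s\}$. Its edges are those of $\mathcal N$ with both ends in $U$, and we require that every vertex of $U$ be reachable from $s$ along them. For $X\subseteq U\setminus\{s\}$, let $b(X)$ be the total demand in $X$, and let $\gamma^-(X)$ be the total capacity of the edges from $U\setminus X$ to $X$. If $U\ne\{s\}$, put
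\[
\rho(U,b)=\max_{\varnothing\ne X\subseteq U\setminus\{s\}}\frac{b(X)}{\gamma^-(X)} .
\]

\begin{lemma}\label{le:peel}
Let $\rho=\rho(U,b)$. The union $X^*$ of all maximizers is a maximizer. Put $U'=U\setminus X^*$ and
\[
b'_v=b_v+\rho\sum_{e=(v,w),\ w\in X^*}\gamma_e\qquad(v\in U'\setminus\{s\}).
\]
Then $(U',b')$ is a system, and $\rho(U',b')<\rho$ unless $U'=\{s\}$.
\end{lemma}

\begin{definition}\label{de:rates}
The \emph{rates} of a system are defined recursively: $\rho_s=0$, $\rho_v=\rho(U,b)$ for $v\in X^*$, and the other vertices have their rates in $(U',b')$. The rates of the network are those of the system with $U=V$, $b_d=1$, and no other demand.
\end{definition}

Thus $\rho_d=1/\gamma$, and the first set removed is the largest destination side of a minimum cut. The rates depend neither on the transit times nor on the inflow.

\begin{example}
Take an edge $(s,v)$ of capacity $2$ and edges $(v,d)$ and $(s,d)$ of capacity $1$. First $X^*=\{d\}$ and $\rho_d=1/2$. This leaves a demand of $1/2$ at $v$, so $\rho_v=1/4$. Under congestion half of the players go through $v$, and a long queue forms on $(s,v)$ only when the inflow exceeds $4$.
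\end{example}

\subsection{Atomic games}

\begin{theorem}\label{th:main}
For every graph and capacities there is a constant $C$ such that the following holds for all transit times and all inflows.
\begin{enumerate}[(a)]
\item In every $\varepsilon$-Nash equilibrium, every player $i$ satisfies
\[
\bigl|t_d(i)-A_i(1/\gamma)\bigr|\le C\,(1+\bar\tau+\varepsilon).
\]
\item In every UFR equilibrium, every player $i$ and every vertex $v$ of her route satisfy
\[
\bigl|t_v(i)-A_i(\rho_v)\bigr|\le C\,(1+\bar\tau).
\]
\end{enumerate}
\end{theorem}

By (b), a player who uses the edge $(v,w)$ waits there for $A_i(\rho_w)-A_i(\rho_v)$ stages, up to a constant. Long queues therefore form only on edges along which the rate increases. Transit times, tie-breaking, and the choice of equilibrium affect only the bounded term. That term must depend on the size of the network: \citet[Proposition~5.5]{SST} give equilibria with $\bar\tau=1$, inflow $\gamma$, and latency $N-1$.

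The idea of the proof is to measure by how much the earliest arrival time at each vertex exceeds the benchmark $A_i$, and to ignore the vertices where it does not. An edge from a vertex with low excess to one with high excess is saturated, and an edge in the opposite direction is unused. Hence the vertices with high excess evolve in a way that does not depend on what happens below them. A potential function decreases in proportion to any large movement of the excesses, and this decrease absorbs the errors caused by atomicity and transit times. The excesses thus stay bounded. It follows that the minimum cut works at capacity, up to a bounded error, throughout each busy period of the benchmark. The part of the network upstream of the cut then faces almost constant demands per player, and the argument can be repeated there.

\subsection{Nonatomic games}

Consider the fluid model as formulated by \citet{CCL}. Time is continuous, capacities are positive reals, transit times are nonnegative reals, and every cycle has positive transit time. The network starts empty and the inflow rate is any locally integrable function. Let $n(\theta)$ be the mass that departs in $[0,\theta]$. In a \emph{Nash flow over time}, flow uses only dynamic shortest paths. Let $\ell_v(\theta)$ be the earliest arrival time at $v$ of a particle that departs at $\theta$.

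\begin{theorem}\label{th:fluid}
For every graph and capacities there is a constant $C$ such that, for all transit times and inflows, every Nash flow over time satisfies
\[
\Bigl|\ell_v(\theta)-\max_{0\le\xi\le\theta}\bigl\{\xi+\rho_v\,(n(\theta)-n(\xi))\bigr\}\Bigr|\le C\,\bar\tau
\qquad\text{for all }v\in V,\ \theta\ge0 .
\]
\end{theorem}

The formula is exact when transit times vanish. If the inflow rate never exceeds $\gamma$, the maximum equals $\theta$ at every vertex, which gives the conjecture of \citet[Section~5.4]{CCO}.

\section{Efficiency of equilibria}\label{se:efficiency}

Write $\Lambda_\varepsilon=1+C(1+\bar\tau+\varepsilon)$, with $C$ as in Theorem~\ref{th:main}, and $\Lambda=\Lambda_0$.

\begin{theorem}\label{th:optimal}
Fix any inflow, any $\varepsilon$-Nash equilibrium $\sigma$, and any profile $\sigma'$. For every $i$:
\begin{enumerate}[(a)]
\item player $i$ arrives under $\sigma$ at most $\Lambda_\varepsilon$ stages after the $i$-th arrival under $\sigma'$;
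\item the total latency of players $1,\dots,i$ is at least $\sum_{j\le i}(\lfloor A_j\rfloor-a_j)$ under $\sigma'$, and at most this sum plus $i\Lambda_\varepsilon$ under $\sigma$.
\end{enumerate}
\end{theorem}

The lower bounds use only the capacity of a minimum cut. They remain valid for a planner who can also hold players back and reorder queues.

If $\delta_t\le\gamma$ for all $t$, then $\lfloor A_i\rfloor=a_i$, so all latencies and queues are bounded. This answers the first open problem of \citet{SST} as far as boundedness is concerned, and bounds the loss relative to the optimum. Theorem~\ref{th:main} also limits the paradoxes of the model. A change of edges or transit times that preserves $\gamma$ alters each latency by at most a constant that depends on the two networks. Making players depart earlier delays nobody by more than a constant, because $A_i$ is nondecreasing in the departure times.

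Since the theorem holds for each inflow separately, it applies to every realization of a random inflow. We give the simplest case.

\begin{corollary}\label{co:random}
Let the $\delta_t$ be independent and identically distributed, with mean $\mu<\gamma$ and finite variance $\varsigma^2$. Almost surely, every profile $\sigma'$ and every Nash equilibrium $\sigma$ satisfy
\[
\liminf_{T\to\infty}\bar L_T(\sigma')\ge\frac{\varsigma^2}{2(\gamma-\mu)}-\frac\gamma2,
\qquad
\limsup_{T\to\infty}\bar L_T(\sigma)\le\frac{\varsigma^2}{2(\gamma-\mu)}+\gamma\Lambda .
\]
\end{corollary}

Hence, if the variance stays bounded away from zero, the price of anarchy is $1+O(\gamma-\mu)$ as $\mu\uparrow\gamma$. This holds however many minimum cuts the network has.

\section{Seasonal inflows}\label{se:seasonal}

Let the inflow repeat a vector $\bdelta=(\delta_1,\dots,\delta_K)$ with average $\gamma$, and let $\bgamma_K=(\gamma,\dots,\gamma)$. An elementary operation moves one player from a stage with more than $\gamma$ players to the next stage, modulo $K$. The distance $D(\bdelta)$ is the least number of operations that turn $\bdelta$ into $\bgamma_K$. The worst equilibrium cost per period is
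\[
\WEq(\mathcal N,K,\bdelta)=K\,\sup_{\sigma\text{ UFR}}\ \limsup_{T\to\infty}\bar L_T(\sigma).
\]
\citet[Proposition~6.3]{SST} show that the extra cost $\WEq(\mathcal N,K,\bdelta)-\WEq(\mathcal N,K,\bgamma_K)$ equals $D(\bdelta)$ in parallel networks. In particular, the long-run cost per period of the single bottleneck is $D(\bdelta)$. They conjecture that the extra cost is at most $D(\bdelta)$ in every network.

\begin{corollary}\label{co:season}
In every network, the long-run cost per period is at least $D(\bdelta)$ under every profile and at most $D(\bdelta)+K\gamma\Lambda$ in every Nash equilibrium. In particular,
\[
\bigl|\WEq(\mathcal N,K,\bdelta)-\WEq(\mathcal N,K,\bgamma_K)-D(\bdelta)\bigr|\le K\gamma\Lambda .
\]
\end{corollary}

If a nonuniform season is stretched by repeating each stage $h$ times, $D$ grows like $h^2$ and the error like $h$. So $D$ is the leading term of the cost of long seasons. The next result shows that an error of order $K$ cannot be avoided.

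\begin{proposition}\label{pr:counter}
Let $\mathcal N$ be the following series-parallel network, for which $\gamma=4$.
\begin{center}
\begin{tabular}{l|cccccc}
edge & $e_0$ & $e_1$ & $e_2$ & $e_3$ & $e_4$ & $e_5$\\ \hline
ends & $(s,u)$ & $(u,v)$ & $(v,d)$ & $(v,d)$ & $(u,d)$ & $(s,d)$\\
transit time & $0$ & $0$ & $0$ & $3$ & $3$ & $5$\\
capacity & $3$ & $2$ & $1$ & $1$ & $1$ & $1$
\end{tabular}
\end{center}
For $K\ge11$ and $\bdelta=(2,4,\dots,4,6)$ we have $D(\bdelta)=2$, while
\[
\WEq(\mathcal N,K,\bgamma_K)\le21K,\qquad \WEq(\mathcal N,K,\bdelta)\ge22K+2 .
\]
\end{proposition}

Thus the extra cost is not bounded by any function of $D(\bdelta)$. The edges $e_1,\dots,e_4$ form, with longer transit times, Example~5.3 of \citet{SST}, which adapts a network of \citet{MLS}. Under uniform inflow this part is forced to waste capacity early. That waste is harmless, because latencies must rise to the transit time of $e_5$ in any case. A slower first stage lets the waste be postponed until $e_5$ is in use, and it then adds to the latency of every later generation.

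\section{Conclusions and open problems}\label{se:conclusion}

Up to a constant, the equilibria of a dynamic congestion game with one source and one destination are described by a family of single-server queues, whatever the inflow. All the inefficiency, all the multiplicity of equilibria, and all the paradoxes that preserve capacity are confined to that constant. We leave the following questions.

\begin{enumerate}[(a)]
\item The constant given by our proof is at least exponential in the number of vertices. Can it be taken polynomial in $N$ and $\bar\gamma$?
\item Is selfish routing still optimal in heavy traffic when capacities, as well as inflows, are random?
\item What replaces Theorem~\ref{th:optimal} when there are several destinations? The additive bound fails. Suppose that $d_1$ can be reached through either of two unit-capacity edges leaving $s$, and $d_2$ only through the first. If $2M$ players bound for $d_1$ are followed at once by $2M$ players bound for $d_2$, an equilibrium needs about $3M$ stages and a planner about $2M$.
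\end{enumerate}

\appendix
\section{Proofs}

\subsection*{Proofs of Section~\ref{se:equilibria}}

\begin{proof}[Proof of Lemma~\ref{le:peel}]
The function $\varphi(X)=\rho\gamma^-(X)-b(X)$ is nonnegative and submodular. Its zeros are therefore closed under union, and $X^*$ is the largest of them. Let $Y$ be a nonempty subset of $U'\setminus\{s\}$, and let $g$ be the capacity of the edges from $U'\setminus Y$ to $Y$. Then
\[
0<\varphi(X^*\cup Y)-\varphi(X^*)=\rho g-b'(Y).
\]
So $g>0$ for every $Y$, which shows that all of $U'$ is reachable from $s$ within $U'$, and $b'(Y)/g<\rho$.
\end{proof}

We derive Theorems~\ref{th:main} and~\ref{th:fluid} from one statement about systems. A \emph{window} is a closed interval $[p,q]$ of parameter values, and $\Delta f=f(q)-f(p)$ denotes the increment of a function over it.

\begin{definition}\label{de:traj}
Let $(U,b)$ be a system and $\eta>0$. An \emph{$\eta$-trajectory} on a compact interval $J=[p_0,p_1]$ is a family of continuous nondecreasing functions on $J$: a count $n$, labels $\ell_v$ for the vertices, and cumulative flows $x_e$ for the edges. With $a=\ell_s$, we require the following.
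\begin{enumerate}[(P1)]
\item For each $v$, we have $\ell_v\ge a$ on $J$ and $\ell_v(p_0)\le a(p_0)+\eta$.
\item For each window and each $v\ne s$,
\[
\Bigl|\sum_{e\text{ into }v}\Delta x_e-\sum_{e\text{ out of }v}\Delta x_e-b_v\Delta n\Bigr|\le\eta .
\]
\item For each window and each edge $e=(v,w)$:
\begin{enumerate}[(i)]
\item $\Delta x_e\le\gamma_e\Delta\ell_w+\eta$;
\item if $\ell_w-\ell_v\ge\eta$ throughout the window, then $\Delta x_e\ge\gamma_e\Delta\ell_w-\eta$;
\item if $\ell_v-\ell_w\ge\eta$ throughout the window, then $\Delta x_e\le\eta$.
\end{enumerate}
\item For each $p\in J$ and each $v$, there is a path from $s$ to $v$ all of whose vertices $u$ satisfy $\ell_u(p)<\ell_v(p)+\eta$.
\end{enumerate}
\end{definition}

These properties are preserved when $\eta$ is increased. Define
\[
W_\rho(q)=\max_{p_0\le p\le q}\{a(p)+\rho\,(n(q)-n(p))\}.
\]
This function is continuous, $W_\rho\ge a$, and $\Delta W_\rho\ge\rho\Delta n$ on every window. Until the end of the proof of the next proposition, the constants in $O(\cdot)$ depend only on the system.

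\begin{proposition}\label{pr:traj}
Every $\eta$-trajectory satisfies $|\ell_v-W_{\rho_v}|=O(\eta)$ on $J$ for every $v\in U$.
\end{proposition}

We first prove an upper bound, in three lemmas. Assume $U\ne\{s\}$, and put
\[
\rho=\rho(U,b),\qquad W=W_\rho,\qquad y_v=(\ell_v-W)^+ .
\]
Note that $y_s=0$. We use the maximum norm on vectors.

A \emph{ranking} is an ordered partition $(B_0,\dots,B_r)$ of $U$ with $s\in B_0$. An edge is \emph{ascending} if its head lies in a higher block than its tail, and \emph{descending} if it lies in a lower one. For $k<j$, let $g_{kj}$ be the capacity of the edges from $B_k$ to $B_j$, and let $g_j=\sum_{k<j}g_{kj}$. The ranking is \emph{admissible} if $g_j>0$ for all $j\ge1$. For an admissible ranking, set $\lambda_0=\rho$ and define $\lambda_r,\dots,\lambda_1\ge0$ and $c_1,\dots,c_r$ by
\begin{equation}\label{eq:lambda}
g_k\lambda_k-\sum_{j>k}g_{kj}\lambda_j=b(B_k),
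\qquad
c_k=\rho\Bigl(g_k-\sum_{j>k}g_{kj}\Bigr)-b(B_k).
\end{equation}
By the definition of $\rho$,
\begin{equation}\label{eq:csum}
\sum_{k=1}^r c_k=\rho\,\gamma^-(U\setminus B_0)-b(U\setminus B_0)\ge0 .
\end{equation}

\begin{lemma}\label{le:drift}
There is $\kappa>0$ such that every admissible ranking satisfies
\[
\sum_{k=1}^rc_k(\lambda_k-\rho)\le-2\kappa\max_k|\lambda_k-\rho| .
\]
\end{lemma}

\begin{proof}
There are finitely many rankings. So it suffices to show that the left side is negative whenever some $\lambda_k$ differs from $\rho$. In that case $\rho>0$, since $\rho=0$ forces $b=0$ and $\lambda=0$. The left side equals
\begin{equation}\label{eq:drift}
\rho\sum_{0\le k<j\le r}g_{kj}(\lambda_j-\lambda_k)-\sum_{k=1}^r b(B_k)(\lambda_k-\rho).
\end{equation}
Let $P=\{k:\lambda_k>0\}$. If $k\notin P$, then \eqref{eq:lambda} gives $b(B_k)=0$ and $g_{kj}=0$ for all $j\in P$ with $j>k$. Multiply the first equation of \eqref{eq:lambda} by $\log(\lambda_k/\rho)$ and sum over $k\in P\setminus\{0\}$:
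\[
\sum_{k<j;\ k,j\in P}g_{kj}\,\lambda_j\log\frac{\lambda_j}{\lambda_k}
=\sum_{k\in P\setminus\{0\}}b(B_k)\log\frac{\lambda_k}{\rho}.
\]
We have $\rho\log(\lambda_k/\rho)\le\lambda_k-\rho$. We also have $\lambda_j\log(\lambda_j/\lambda_k)\ge\lambda_j-\lambda_k$, strictly unless $\lambda_j=\lambda_k$. The terms of the first sum in \eqref{eq:drift} with $j\notin P$ equal $-g_{kj}\lambda_k\le0$. Hence \eqref{eq:drift} is at most zero, and it vanishes only if $\lambda_j=\lambda_k$ whenever $g_{kj}>0$. By admissibility, this would make every $\lambda_j$ equal to $\lambda_0=\rho$.
\end{proof}

With this $\kappa$, define the potential
\[
\Phi(y)=\rho\sum_{e=(v,w)}\gamma_e\,(y_w-y_v)^+-\sum_{v\ne s}b_vy_v+\kappa\|y\| .
\]
The first two terms together equal $\int_0^\infty[\rho\gamma^-(X_h)-b(X_h)]\,dh$, where $X_h=\{v:y_v>h\}$. The integrand is nonnegative, so
\begin{equation}\label{eq:coercive}
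\Phi(y)\ge\kappa\|y\| .
\end{equation}

A window \emph{respects} a ranking if, throughout the window, $y_w\ge y_v+\eta$ whenever $w$ lies in a higher block than $v$. In that case $y_w>0$, so $\ell_w=W+y_w$ and $\ell_w-\ell_v\ge\eta$. The \emph{spread} at a parameter value is the largest difference $y_w-y_v$ between two vertices of the same block.

\begin{lemma}\label{le:core}
Suppose that a window respects a ranking, and that the spread is at most $R$ at both endpoints, where $R\ge\eta$. Then $\Delta\Phi+\kappa\|\Delta y\|\le O(R)$.
\end{lemma}

Nothing is assumed about the spread inside the window, or about the length of the window.

\begin{proof}
On $B_0$ we have $y_v\le R$ at both endpoints, which settles the case $r=0$. Let $r\ge1$ and choose $v_k\in B_k$ for each $k\ge1$. The path to $v_k$ given by (P4) avoids all higher blocks, so it enters $B_k$ by an ascending edge. Thus the ranking is admissible.

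For $v\in B_k$ with $k\ge1$ we have $\Delta\ell_v=\Delta\ell_{v_k}+O(R)$. By (P3), $\Delta x_e=\gamma_e\Delta\ell_w+O(\eta)$ on an ascending edge with head $w$, and $\Delta x_e=O(\eta)$ on a descending edge. Sum (P2) over $B_k$. The edges inside the block cancel, and we obtain
\[
g_k\Delta\ell_{v_k}-\sum_{j>k}g_{kj}\Delta\ell_{v_j}=b(B_k)\Delta n+O(R).
\]
Solving for $k=r,\dots,1$ gives $\Delta\ell_{v_k}=\lambda_k\Delta n+O(R)$. Put $G=\Delta W-\rho\Delta n\ge0$ and $M=\Delta n\,\max_k|\lambda_k-\rho|$. Then
\[
\Delta y_v=(\lambda_k-\rho)\Delta n-G+O(R)\qquad(v\in B_k,\ k\ge1),
\]
so $\|\Delta y\|\le M+G+O(R)$. At each endpoint, $\Phi(y)=\sum_{k\ge1}c_ky_{v_k}+\kappa y_{v_r}+O(R)$. Lemma~\ref{le:drift} and \eqref{eq:csum} now give
\[
\Delta\Phi\le-2\kappa M+\kappa(M-G)+O(R)=-\kappa(M+G)+O(R). \qedhere
\]
\end{proof}

\begin{lemma}\label{le:induction}
We have $\ell_v\le W+O(\eta)$ on $J$ for every $v\in U$.
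\end{lemma}

\begin{proof}
Put $\kappa_r=2^{\,r+1-|U|}\kappa$. We show by downward induction on $r$ that there are constants $C_r$, depending only on the system, such that
\begin{equation}\label{eq:ind}
\Delta\Phi+\kappa_r\|\Delta y\|\le C_r\eta
\end{equation}
on every window that respects a ranking with $r+1$ blocks. If $r=|U|-1$, the spread is zero and Lemma~\ref{le:core} applies with $R=\eta$.

Assume \eqref{eq:ind} for $r+1$, and consider a window that respects a ranking with $r+1$ blocks. Put
\[
R=4|U|\,\eta\,\max\{1,\,C_{r+1}/\kappa_r\}.
\]

Suppose first that the spread is at least $R$ throughout the window. At the left endpoint, the sorted values of $y$ in some block have a gap of at least $R/|U|$. Split that block at the gap. If the block is $B_0$, then $s$ stays in the lower part because $y_s=0$. End a first piece of the window when $y$ first reaches distance $R/(4|U|)$ from its initial value, or at the end of the window if this never happens. On this piece the gap remains at least $R/(2|U|)\ge\eta$, so the finer ranking is respected. Repeat from the end of the piece, with a new split of the original ranking. By uniform continuity there are finitely many pieces. On each piece but the last, the induction hypothesis and the choice of $R$ give
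\[
\Delta\Phi+2\kappa_r\|\Delta y\|\le C_{r+1}\eta\le\kappa_r\|\Delta y\|,
\]
that is, $\Delta\Phi+\kappa_r\|\Delta y\|\le0$. On the last piece this quantity is at most $C_{r+1}\eta$. By the triangle inequality, it is at most $C_{r+1}\eta$ on the whole window.

Otherwise, take the first and the last parameter in the window at which the spread is at most $R$. Between them Lemma~\ref{le:core} applies. The parts of the window before the first and after the last are either single points or covered by the previous case. Adding the three estimates gives $\Delta\Phi+\kappa_r\|\Delta y\|\le2C_{r+1}\eta+O(R)$, which proves \eqref{eq:ind} for $r$.

Every window respects the ranking with the single block $U$. By (P1), $\Phi(y(p_0))=O(\eta)$. Hence $\Phi(y)=O(\eta)$ on $J$, and \eqref{eq:coercive} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:traj}]
We use induction on $|U|$. The claim is trivial for $v=s$, since $W_0=a$. Let $X^*$ and $(U',b')$ be as in Lemma~\ref{le:peel}. Fix $q\in J$, and let $p$ attain the maximum that defines $W(q)$. Since $W(p)\ge a(p)$ and $\Delta W\ge\rho\Delta n$ on every window, we must have
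\begin{equation}\label{eq:busy}
W(q')=a(p)+\rho\,(n(q')-n(p))\qquad\text{for all }q'\in[p,q].
\end{equation}

\emph{The vertices of $X^*$.} Consider a window $[p,q']$ with $q'\le q$. Sum (P2) over $X^*$ and use $b(X^*)=\rho\gamma^-(X^*)$:
\begin{equation}\label{eq:tight}
\sum_{e\text{ into }X^*}(\rho\gamma_e\Delta n-\Delta x_e)+\sum_{e\text{ out of }X^*}\Delta x_e=O(\eta).
\end{equation}
Let $e$ enter $X^*$ at $w$. By (P3)(i), the inequality $\ell_w(p)\ge a(p)$, and \eqref{eq:busy},
\[
\rho\gamma_e\Delta n-\Delta x_e\ge\gamma_e\,\bigl(W(q')-\ell_w(q')\bigr)-\eta .
\]
By Lemma~\ref{le:induction}, every term in \eqref{eq:tight} is thus at least $-O(\eta)$. So every term is $O(\eta)$ in absolute value. This has two consequences. First, $\ell_w\ge W-O(\eta)$ on $[p,q]$ for the head $w$ of each edge entering $X^*$. Every path from $s$ to a vertex of $X^*$ contains such a head, so (P4) and Lemma~\ref{le:induction} give
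\begin{equation}\label{eq:top}
|\ell_v-W|=O(\eta)\quad\text{on }[p,q]\text{ for all }v\in X^*.
\end{equation}
Second, by subtracting two windows that start at $p$, on every window inside $[p,q]$ we have
\begin{equation}\label{eq:cutflow}
\Delta x_e=\rho\gamma_e\Delta n+O(\eta)\ \text{ for }e\text{ into }X^*,
\qquad
\Delta x_e=O(\eta)\ \text{ for }e\text{ out of }X^*.
\end{equation}

\emph{The other vertices.} Restricted to $U'$ and to $[p,q]$, our functions form an $O(\eta)$-trajectory of $(U',b')$. Indeed, (P1) follows from Lemma~\ref{le:induction} and $W(p)=a(p)$. Property (P2) follows from \eqref{eq:cutflow} and the definition of $b'$, and (P3) is inherited. For (P4), take the path to $v\in U'$ given by the original trajectory. If it avoids $X^*$, keep it. If not, then $\ell_v\ge W-O(\eta)$ by \eqref{eq:top}. All labels are at most $W+O(\eta)$, so any path from $s$ to $v$ within $U'$ will do.

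By the induction hypothesis, for $v\in U'$,
\[
\ell_v(q)=\max_{p\le p'\le q}\{a(p')+\rho_v\,(n(q)-n(p'))\}+O(\eta).
\]
Finally, $\rho_v\le\rho$ by Lemma~\ref{le:peel}. So for $p'<p$ we have $a(p')+\rho_v(n(p)-n(p'))\le W(p)=a(p)$. Such $p'$ do not increase the maximum, which therefore equals $W_{\rho_v}(q)$.
\end{proof}

We now turn an atomic equilibrium into a trajectory. Fix an $\varepsilon$-Nash equilibrium $\sigma$. Latencies are integers, so we may assume that $\varepsilon$ is an integer.

Let $Z$ be an initial segment of the line of $e$. Denote by $r_e(Z)$ the first stage at which a player standing immediately behind $Z$ could leave, disregarding her own transit time, with $r_e(\varnothing)=-\infty$. If she enters at stage $z$, she leaves at $\max\{z+\tau_e,r_e(Z)\}$. Appending her to $Z$ makes $r_e$ equal to her leaving stage or to the next stage.

We run through \emph{steps} $p=0,1,2,\dots$, keeping a clock $a(p)$ and a count $n(p)$, with $a(0)=1$ and $n(0)=0$. If player $n(p)+1$ departs at stage $a(p)$, the next step increases the count by one. Otherwise it increases the clock by one. Let $p_i$ be the step with $(a,n)=(a_i,i-1)$. Let $x_e(p)$ be the number of players among $1,\dots,n(p)$ whose route contains $e$.

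For an edge $e$ put $f_e(z)=\max\{z+\tau_e,r_e(Z)\}$, where $Z$ is the following set. If $e$ leaves $s$, it consists of the users of $e$ among $1,\dots,n(p)$. Otherwise it consists of the players who enter $e$ strictly before stage $z$. Set $\ell_s(p)=a(p)$, and let $\ell_w(p)$ be the minimum, over paths from $s$ to $w$, of the composition of the maps $f_e$ applied to $a(p)$. The maps are nondecreasing and satisfy $f_e(z)\ge z$. Therefore $\ell_w\le f_e(\ell_v)$ for every edge $e=(v,w)$, and every vertex is reached by a simple \emph{tight} path, along which equality holds and the labels do not decrease.

Put $H=(\bar\gamma+1)^N$. We use three facts.
\begin{enumerate}[(F1)]
\item \emph{The labels are nondecreasing in $p$ and increase by at most $H$ per step.} On an edge leaving $s$, a step increases $f_e(a)$ by zero or one. At most $\bar\gamma$ players enter any other edge in one stage, so on such an edge $f_e(z+1)\le f_e(z)+\bar\gamma$.
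\item \emph{If $i>n(p)$, then $t_v(i)\ge\ell_v(p)$ at each vertex of her route. For any $i$, if $t_v(i)\ge\ell_v(p)$ at some vertex $v\ne s$ of her route, then $t_d(i)\ge\ell_d(p)$.} In both cases, on each successive edge she stands behind the set $Z$ that defines $f_e$ at the label of its tail.
\item \emph{For every edge $e=(v,w)$, exactly $\gamma_e$ players leave $e$ at each stage $\theta$ with $\ell_v(p)+\tau_e\le\theta<\ell_w(p)$.} Indeed, $\theta<r_e(Z)$ for the set $Z$ that defines $f_e(\ell_v(p))$, and all members of $Z$ have completed their transit by stage $\theta$. If fewer than $\gamma_e$ players left at $\theta$, we would have $r_e(Z)\le\theta$.
\end{enumerate}

A deviation changes the passage times of other players, so the labels need not be attainable. The next lemma shows that they nearly are.

\begin{lemma}\label{le:deviate}
If player $k$ switches to a route that begins with a path to $v$ that is tight at step $p_k$, then she passes $v$ by stage $\ell_v(p_k)+H$.
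\end{lemma}

\begin{proof}
Write $\ell=\ell(p_k)$, and let $\sigma'$ be the new profile. Call the passage of a player at a vertex $u$ \emph{early} if $u=s$ and the player precedes $k$, or if $u\ne s$ and it occurs before stage $\ell_u$. By (F2), player $k$ has no early passage under $\sigma$.

We claim that $\sigma$ and $\sigma'$ have the same early passages, at the same stages. This is clear at $s$. For the other vertices we argue by induction on the stage, then on the player, then along her route. Suppose that, in one of the two profiles, a player leaves $e=(u,w)$ at a stage $\theta<\ell_w$. If her passage at $u$ were not early, she would stand behind all the early entrants of $e$. By the induction hypothesis these are the same as under $\sigma$, so she would leave no sooner than $f_e(\ell_u)\ge\ell_w$. Hence her passage at $u$ is early. It is then common to both profiles, so she is not player $k$ and takes $e$ in both. Everybody ahead of her on $e$ is also an early entrant, and by the induction hypothesis this part of the line is the same in both profiles. So she leaves $e$ at $\theta$ in both, which proves the claim.

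Under $\sigma'$, player $k$ reaches the first vertex after $s$ exactly at its label. Suppose that she enters a later edge $(u,w)$ of the tight path at stage $\ell_u+h$, where $h\ge0$. Apart from the early entrants, at most $\bar\gamma(h+1)$ players are ahead of her. So she leaves by stage $\ell_w+h+\bar\gamma(h+1)$. Thus each edge multiplies $h+1$ by at most $\bar\gamma+1$.
\end{proof}

With (F2), the lemma gives
\begin{equation}\label{eq:nash}
\ell_d(p_k)\le t_d(k)\le\ell_d(p_k)+H+\varepsilon\qquad\text{for every player }k .
\end{equation}
If $\sigma$ is a UFR equilibrium, then moreover
\begin{equation}\label{eq:ufr}
\ell_v(p_k)\le t_v(k)\le\ell_v(p_k)+H\qquad\text{for every vertex $v$ of her route}.
\end{equation}
To see this, let $v$ be the last vertex of her route at which the upper bound fails. All later vertices of the route have labels greater than $\ell_v(p_k)$, so they do not lie on a tight path to $v$. That path, followed by the rest of her route, is therefore a route. By Lemma~\ref{le:deviate} it brings her to $v$ earlier, a contradiction.

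Put $m=\bar\gamma\,(2H+2\varepsilon+1)$.

\begin{lemma}\label{le:order}
If $n(p)\ge i+m$, then $t_v(i)<\ell_v(p)$ at every vertex $v\ne s$ of the route of player $i$.
\end{lemma}

\begin{proof}
Otherwise $\ell_d(p)\le t_d(i)$ by (F2). For $i\le k\le i+m$, we get from \eqref{eq:nash} and (F1) that
\[
t_d(i)-H-\varepsilon\le\ell_d(p_i)\le t_d(k)\le\ell_d(p)+H+\varepsilon\le t_d(i)+H+\varepsilon .
\]
So $m+1$ players reach $d$ within $2H+2\varepsilon+1$ stages, although at most $\bar\gamma$ can do so per stage.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We verify Definition~\ref{de:traj} for the system with $U=V$, $b_d=1$, and no other demand. We begin with integer parameters.

By (F2), nobody passes $v$ before $\ell_v(0)$. Hence $f_e(\ell_v(0))=\ell_v(0)+\tau_e$ for each edge $e$ leaving $v$, and all labels at step $0$ are at most $a(0)+N\bar\tau$. This gives (P1). Property (P2) holds with no error, and tight paths give (P4).

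Let $e=(v,w)$. By (F2) and Lemma~\ref{le:order}, the number of players who leave $e$ before stage $\ell_w(p)$ lies between $x_e(p)-m$ and $x_e(p)$. So, for every window $[p,q]$,
\begin{equation}\label{eq:count}
\bigl|\Delta x_e-\#\{\text{players who leave $e$ at a stage in }[\ell_w(p),\ell_w(q))\}\bigr|\le m .
\end{equation}
This gives (P3)(i). Suppose that $\ell_w-\ell_v\ge\bar\tau+H$ throughout the window. For $p<p'\le q$, (F1) gives $\ell_v(p')+\tau_e\le\ell_w(p'-1)$. By (F3), $\gamma_e$ players leave $e$ at every stage in $[\ell_w(p'-1),\ell_w(p'))$. Summing over $p'$ and using \eqref{eq:count} gives (P3)(ii).

For (P3)(iii), put $H'=N(\bar\tau+2m+1)$ and suppose that $\ell_v-\ell_w>H'$ throughout the window. We show that no player $i$ with $n(p)<i\le n(q)-m$ uses $e$, so that $\Delta x_e\le m$. Let $q'$ be the first step with count $i+m$. Then $p\le p_i<q'\le q$. For any edge $(u,u')$, \eqref{eq:count} shows that at most $2m+1$ players leave it at stages in $[\ell_{u'}(p_i),\ell_{u'}(q'))$. By (F3) at step $q'$,
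\[
\ell_{u'}(q')\le\max\{\ell_{u'}(p_i),\ \ell_u(q')+\bar\tau\}+2m+1 .
\]
Applying this along a path to $v$ that is tight at step $p_i$, we obtain
\[
\ell_v(q')\le\max\{\ell_v(p_i),\,a(q')\}+H' .
\]
If player $i$ used $e$, then $\ell_v(p_i)\le t_v(i)\le t_w(i)<\ell_w(q')$ by (F2) and Lemma~\ref{le:order}. Since $a(q')\le\ell_w(q')$, we would get $\ell_v(q')\le\ell_w(q')+H'$, a contradiction.

Now interpolate all functions linearly between steps. In one step, $n$ and the $x_e$ change by at most $1$ and the labels by at most $H$. Hence passing to real parameters adds at most $2+2\bar\gamma H$ to the errors. On every interval $[0,p_1]$ we thus have an $\eta$-trajectory with $\eta=C'(1+\bar\tau+\varepsilon)$, where $C'$ depends only on $N$ and $\bar\gamma$.

For $\rho\ge0$, the function $a-\rho n$ increases during clock steps and does not increase during departure steps. Its maximum over $[0,p_i]$ is therefore attained at some $p_j$ with $j\le i$, so $W_\rho(p_i)=A_i(\rho)$. Proposition~\ref{pr:traj} gives $|\ell_v(p_i)-A_i(\rho_v)|=O(\eta)$ for all $v$. Parts (a) and (b) follow from \eqref{eq:nash} and \eqref{eq:ufr}.
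\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fluid}]
We use the following facts from \citet[Section~2]{CCL}. The labels are continuous and nondecreasing. At each $\theta$, every vertex is reached by a path of active edges, and labels do not decrease along active edges. Let $x_e(\theta)$ be the mass that leaves $e=(v,w)$ by time $\ell_w(\theta)$. Then $x(\theta)$ is an $s$--$d$ flow of value $n(\theta)$, and $x_e$ is constant on every interval on which $e$ is inactive. Finally, the outflow rate of $e$ is at most $\gamma_e$, and equals $\gamma_e$ almost everywhere on $(\ell_v(\theta)+\tau_e,\ell_w(\theta))$.

Take $\theta$ as the parameter and any $\eta>N\bar\tau$. Property (P1) holds because the network starts empty. Properties (P2), (P3)(i), (P3)(iii), and (P4) are immediate from the facts above. If $\ell_w-\ell_v\ge\eta$ throughout $[p,q]$, then by continuity the intervals $(\ell_v(\theta)+\tau_e,\ell_w(\theta))$, $\theta\in[p,q]$, cover $(\ell_w(p),\ell_w(q))$. This gives (P3)(ii). Lemma~\ref{le:peel} and Proposition~\ref{pr:traj} make no use of integrality. Apply the proposition and let $\eta\downarrow N\bar\tau$.
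\end{proof}

\subsection*{Proofs of Section~\ref{se:efficiency}}

\begin{proof}[Proof of Theorem~\ref{th:optimal}]
Take any $i$ players, and let $T$ be the stage at which the last of them arrives under $\sigma'$. For $j\le i$, at least $i-j+1$ of them have number $j$ or more. Each of these leaves an edge of a fixed minimum cut at a stage between $a_j$ and $T$. Hence $\gamma(T-a_j+1)\ge i-j+1$, that is, $T\ge a_j+\lfloor(i-j)/\gamma\rfloor$. Maximizing over $j$ gives $T\ge\lfloor A_i\rfloor$.

It follows that the $j$-th arrival within any set of players occurs no sooner than $\lfloor A_j\rfloor$. Under $\sigma$, Theorem~\ref{th:main} gives $t_d(j)\le\lfloor A_j\rfloor+\Lambda_\varepsilon$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:random}]
The backlog of the single bottleneck satisfies $Q_t=(Q_{t-1}+\delta_t-\gamma)^+$. By Little's law, its average total latency converges almost surely to the stationary mean $\mathbb EQ$. Let $I=(\gamma-Q_{t-1}-\delta_t)^+$ be the unused capacity in the stationary regime. The standard moment identities for this recursion \citep[Chapter~X]{Asm} are
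\[
\mathbb EI=\gamma-\mu,\qquad 2(\gamma-\mu)\,\mathbb EQ=\varsigma^2+(\gamma-\mu)^2-\mathbb EI^2 .
\]
Since $0\le I\le\gamma$, we have $(\gamma-\mu)^2\le\mathbb EI^2\le\gamma(\gamma-\mu)$. So $\mathbb EQ$ lies between $\varsigma^2/(2(\gamma-\mu))-\gamma/2$ and $\varsigma^2/(2(\gamma-\mu))$. Apply Theorem~\ref{th:optimal}(b), noting that the number of players per stage averages to $\mu<\gamma$.
\end{proof}

\subsection*{Proofs of Section~\ref{se:seasonal}}

\begin{proof}[Proof of Corollary~\ref{co:season}]
The single bottleneck has long-run cost $D(\bdelta)$ per period, and each period has $K\gamma$ players. So the first sentence is Theorem~\ref{th:optimal}(b). Applying it to $\bdelta$ and to $\bgamma_K$ gives the inequality.
\end{proof}

For the counterexample we need the sequential description of UFR equilibria \citep[compare][]{WHK,SST}. Let $\hat\ell_v(i)$ be the earliest stage at which player $i$ can pass $v$ if all later players are deleted and she stands behind all her predecessors in every line. Call her \emph{greedy} if her route attains these values at all its vertices.

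\begin{lemma}\label{le:greedy}
In an acyclic network, a profile is a UFR equilibrium if and only if all players are greedy. In that case $t_v(i)=\hat\ell_v(i)$ along each route, and $\hat\ell_v(i)$ is nondecreasing in $i$.
\end{lemma}

\begin{proof}
Suppose that players $1,\dots,i-1$ are greedy. We show by induction that, whatever the others do, each $j<i$ passes her vertices at the stages $\hat\ell(j)$, and no player $j\ge i$ passes any $v$ before $\hat\ell_v(i)$. This is clear for $i=1$. Assume it for $i$. Departure stages and lines only grow with the player's number, so $\hat\ell(j)\le\hat\ell(i)$ for $j<i$. Hence players $1,\dots,i-1$ are ahead of all others in every line. On a path that attains $\hat\ell(i)$, player $i$ is ahead of all later players. She can therefore pass any vertex $v$ at stage $\hat\ell_v(i)$, and no sooner. So she satisfies the UFR condition if and only if she is greedy. If she is, all later players stand behind $1,\dots,i$ in every line, which gives the statement for $i+1$.
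\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:counter}]
Moving two players from the last stage to the first gives $\bgamma_K$, so $D(\bdelta)=2$. In this proof stages are numbered from $0$. For $j=2,3,4,5$, let $R_j$ be the route that ends with $e_j$. The players who arrive at stage $\theta$ form \emph{layer} $\theta$. Each layer has four \emph{slots}, one on each of $e_2,\dots,e_5$, and an unused slot is \emph{wasted}. The vertices $u$ and $v$ each have one incoming edge. So, by Lemma~\ref{le:greedy}, the UFR equilibria are obtained by letting each player in turn take a free slot in the earliest layer that she can reach.

\emph{Uniform inflow.} Number the players from $0$, so that player $k$ departs at $\lfloor k/4\rfloor$. Players $0,1,2,3$ must take $R_2$, and they arrive at stages $0,1,2,3$. Players $4$ and $5$ take $R_2$ and $R_4$, in either order, and form layer $4$. In layers $0$ to $4$, fourteen slots are wasted.

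Let $n_j$ be the number of players who have chosen $e_j$ so far. We claim that at the start of each layer $\theta\ge5$,
\[
n_2=\theta,\qquad n_3\in\{\theta-5,\theta-6\},\qquad n_4=\theta-4,\qquad n_5\le\theta-5,
\]
and that the next player can always pass $u$ at $\lfloor n_0/3\rfloor$ and $v$ at $\lfloor n_1/2\rfloor$. This holds for $\theta=5$. While layer $\theta$ is being filled, we have $n_0\ge3\theta-10$ and $n_1\ge2\theta-6$. Therefore $n_5\le\theta-4\le\lfloor n_0/3\rfloor$ and $n_4\le\theta-3\le\lfloor n_1/2\rfloor$. These inequalities give
\[
\lfloor(n_0+n_5)/4\rfloor\le\lfloor n_0/3\rfloor\le\lfloor n_1/2\rfloor .
\]
The left side is the departure stage of the next player. So $e_0$ and $e_1$ continue to work without gaps, and the passage times are as claimed. Next, in layer $\theta$:
\begin{itemize}
\item while the slot on $e_2$ is free, $n_1\le2\theta-4$, so the next player can reach it;
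\item while the slot on $e_4$ is free, $n_0\le3\theta-7$, so she can pass $u$ by $\theta-3$ and reach it;
\item if $n_3=\theta-6$ and the slot on $e_3$ is free, then $n_1\le2\theta-5$, so she can pass $v$ by $\theta-3$ and reach it.
\end{itemize}
None of these slots can be wasted, which proves the claim for $\theta+1$. In particular, after layer $4$ at most one slot is wasted on $e_2,e_3,e_4$ altogether.

If the slot on $e_5$ in layer $\theta\ge4$ is wasted, the first player of a later layer departs after stage $\theta-5$. So layers $0,\dots,\theta$ contain at least $4(\theta-4)$ players and at most $20$ wasted slots. Hence the total number $\omega$ of wasted slots is at most $21$. Eventually player $k$ arrives at $\lfloor(k+\omega)/4\rfloor$, and each generation has total latency $\omega$. Thus $\WEq(\mathcal N,K,\bgamma_K)\le21K$.

\emph{Seasonal inflow.} Consider first the inflow $(2,4,4,\dots)$. Number the players from $2$, so that again player $k$ departs at $\lfloor k/4\rfloor$. The table defines a profile. It lists the routes in order of priority, with the stages of passage at $u$ and $v$ in parentheses.
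\begin{center}\small
\begin{tabular}{c|c|l}
layer $\theta$ & players & routes\\ \hline
$0,1$ & $\theta+2$ & $R_2\,(0,0)$\\
$2,3$ & $\theta+2$ & $R_2\,(1,1)$\\
$4$ & $6,7$ & $R_4\,(1)$, \ $R_2\,(2,2)$\\
$5,\dots,12$ & $3\theta-7,\dots,3\theta-5$ & $R_3\,(\theta-3,\theta-3)$, \ $R_4\,(\theta-3)$, \ $R_2\,(\theta-2,\theta-2)$\\
$13$ & $32,\dots,35$ & $R_3\,(10,10)$, \ $R_4\,(10)$, \ $R_2\,(11,11)$, \ $R_5$\\
$14$ & $36,37,38$ & $R_3\,(11,11)$, \ $R_2\,(11,12)$, \ $R_5$\\
$15$ & $39,40,41$ & $R_2\,(12,12)$, \ $R_4\,(12)$, \ $R_5$\\
$\ge16$ & $4\theta-22,\dots,4\theta-19$ & $R_2\,(\theta-4,\theta-3)$, \ $R_3\,(\theta-3,\theta-3)$, \ $R_4\,(\theta-3)$, \ $R_5$
\end{tabular}
\end{center}
The profile is greedy if no wasted slot can be reached by the first player of the next layer. Leaving aside the slots that are too early for anybody, the cases are these.
\begin{itemize}
\item Player $6$ can pass $u$ at $1$ and $v$ at $2$, too late for $e_4$ and $e_3$ in layer $3$.
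\item Player $8$ passes $v$ at $2$, too late for $e_3$ in layer $4$.
\item For $5\le\theta\le12$, player $3\theta-4$ departs no sooner than $\theta-4$, too late for $e_5$ in layer $\theta$.
\item Player $39$ passes $u$ at $12$, too late for $e_4$ in layer $14$.
\item Player $42$ passes $v$ at $13$, too late for $e_3$ in layer $15$.
\end{itemize}
So this is a UFR equilibrium. Every player $k\ge42$ arrives at $\lfloor(k+22)/4\rfloor$, and each late generation has total latency $22$.

The periodic inflow $\bdelta$ is obtained by letting players $4hK$ and $4hK+1$ depart one stage earlier, for every $h\ge1$. As $K\ge11$, these players come after layer $15$. From then on $e_0$ and $e_5$ work at capacity, and the stage at which a player can leave either edge is determined by her predecessors in its line. The earlier departures therefore change none of the values $\hat\ell_u,\hat\ell_v,\hat\ell_d$. The profile remains greedy, with the same arrival times, and its long-run cost per period is $22K+2$.
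\end{proof}

\end{document}
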